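\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theo}{\indent\sc Theorem}[section]
\newtheorem{lemm}[theo]{\indent\sc Lemma}
\newtheorem{cor}[theo]{\indent\sc Corollary}
\newtheorem{prop}[theo]{\indent\sc Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CG}{\mathbb C\Gamma}
\newcommand{\NN}{\mathcal N}
\newcommand{\tN}{\widetilde N}
\newcommand{\h}{\mathcal H}
\newcommand{\Dom}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\Pl}{\mathcal P}
\newcommand{\Ir}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\V}{\mathcal V}
\newcommand{\ot}{\otimes}
\newcommand{\ttau}{(\tau\otimes\tau)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title[The cup subalgebra, the radial MASA and the generator MASA]{The cup subalgebra and the radial MASA are isomorphic to the generator MASA}
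\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cup subalgebra of any non trivial subfactor planar algebra has a free complement generated by one Haar unitary. The same holds for the radial MASA of a free group factor, which is therefore carried onto the generator MASA by an automorphism.
\end{abstract}

\maketitle

\section*{Introduction}

A von Neumann subalgebra $A$ of a II$_1$ factor $M$ is \textit{freely complemented} if $M=A*K$ for some subalgebra $K$. The basic example is the generator maximal abelian subalgebra (MASA) $W^*(u_1)$ of $L(\F_n)=W^*(u_1,\dots,u_n)$. Popa \cite{Po83} proved that it is maximal amenable. Houdayer \cite{Ho} showed that it is even absorbing: it contains every amenable subalgebra with which it has a diffuse intersection.

Two other families of MASAs were found to behave in the same way, although no free complement was available. The first consists of the \textit{radial MASAs}, generated by $\sum_i(u_i+u_i^*)\in L(\F_n)$. They are maximal amenable by Cameron et al.\ \cite{CFRW} and absorbing by Wen \cite{We}. The second consists of the \textit{cup subalgebras} of the factors that Guionnet, Jones, Shlyakhtenko and Walker \cite{GJS10,JSW} attach to subfactor planar algebras. They are maximal amenable by Brothier \cite{Br} and absorbing by Brothier and Wen \cite{BW}. Absorption is now known for all maximal amenable subalgebras of free group factors, by the solution of the Peterson--Thom conjecture \cite{Hay,BeC,BoC}.

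Much less is known about the isomorphism classes of these inclusions. Brothier \cite{Br} asked whether some cup subalgebra is isomorphic to a radial MASA, and \cite{BW} adds the same question for the generator MASA. Popa asked whether all maximal amenable subalgebras of $L(\F_n)$ are freely complemented, and the radial MASA was proposed as a possible counterexample in \cite[Remark 1.4]{BP}; see also \cite{BDH}. Recently, Shlyakhtenko \cite{Sh26a} found a free complement for the commutator MASA of $L(\F_2)$. OpenAI \cite{OAI} then proved that the free group factors are isomorphic, and Shlyakhtenko \cite{Sh26b} gave relative and $C^*$-algebraic versions of that result.

In this paper we determine the cup and the radial inclusions up to isomorphism.

\begin{theo}\label{main}
Let $A\subset M$ be the cup subalgebra of a subfactor planar algebra of modulus $\delta>1$, or the radial MASA of $L(\F_n)$ with $2\leqslant n<\infty$. Then there is a Haar unitary $v\in M$, free from $A$, such that
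$$M=A*W^*(v).$$
Thus all these inclusions are isomorphic to the generator MASA of $L(\F_2)$. Moreover, some automorphism of $L(\F_n)$ maps the radial MASA onto the generator MASA.
\end{theo}

This answers the questions of \cite{Br,BW} quoted above, for every subfactor planar algebra. Together with \cite{Po83,Ho}, it implies the main theorems of \cite{Br,BW,CFRW,We}. Unshaded planar algebras are not considered here.

Section \ref{sec_abs} shows how to absorb a free semicircular element into $L(\F_n)$ while fixing a given subalgebra. The strategy, which is to move a long word by a lot while moving the generators by little, is that of \cite{OAI,Sh26b}. The derivations used there are polynomial. To fix the radial MASA we use infinitely supported ones, and this calls for different estimates. In Section \ref{sec_cup} we give an explicit free complement of the cup subalgebra. In Section \ref{sec_rad} we prove a Poincar\'e inequality relative to the radial MASA, and use it to rotate that MASA onto the algebra of a free semicircular element.

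All isomorphisms are trace preserving. The letters $c,C$ denote positive constants which may change from line to line.

\section{Derivations and free absorption}\label{sec_abs}

\subsection{Smooth derivations}
Fix $2\leqslant n<\infty$. Let $\Gamma=\F_n$ with generators $u_1,\dots,u_n$, and let $N=L(\Gamma)$ with trace $\tau$. Put $\NN=N\overline\ot N^{op}$, so that $(a\ot b)(a'\ot b')=aa'\ot b'b$, and let $\NN_0=\CG\ot\CG\subset\NN$. The $N$-bimodule structure is $a\cdot X\cdot b=(a\ot b)X$. We write $(a\ot b)\#y=ayb$. The map $J(a\ot b)=b^*\ot a^*$ extends to an antilinear automorphism of $\NN$.

The degree of $g\in\Gamma$ is its length $|g|$, and that of $g\ot g'$ is $|g|+|g'|$. We denote by $X^{(m)}$ the part of degree $m$ of a vector $X$ in $L^2(N)$ or $L^2(\NN)$. We call $X$ \textit{smooth} if $\Vert X^{(m)}\Vert_2$ is rapidly decreasing, i.e.\ is $O(m^{-p})$ for all $p$. The groups $\Gamma$ and $\Gamma\times\Gamma$ have rapid decay \cite{Haa,Jol}: $\Vert X\Vert\leqslant C(1+m)^C\Vert X\Vert_2$ if $X$ is supported in degrees at most $m$. Hence $\Vert X^{(m)}\Vert$ is rapidly decreasing for smooth $X$, and the smooth elements form $*$-subalgebras of $N$ and $\NN$.

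Let $\partial_i:\CG\to\NN_0$ be the derivation that sends $u_i$ to $1\ot1$ and the other generators to $0$. For a reduced word $g$, each occurrence $g=\alpha u_i\beta$ contributes $\alpha\ot\beta$ to $\partial_ig$, and each occurrence $g=\alpha u_i^{-1}\beta$ contributes $-\alpha u_i^{-1}\ot u_i^{-1}\beta$. These tensors are distinct, have degree $|g|\pm1$, and determine $g$. Thus
\begin{equation}\label{eq_number}
\sum_i\Vert\partial_ia\Vert_2^2=\sum_g|g|\,|a_g|^2\quad\text{for all } a=\sum_ga_gg\in\CG.
\end{equation}
Every derivation $d:\CG\to\NN$ has the form $d_T(a)=\sum_i\partial_i(a)T_i$, where $T_i=d(u_i)$. We put $\Vert T\Vert=\sum_i\Vert T_i\Vert$, and call $d$ \textit{smooth} if all $T_i$ are smooth.

The functional $\ttau\circ d_{T^{(m)}}$ is supported in degrees $m\pm1$ and has $L^2$-norm at most $\sqrt{m+1}\Vert T^{(m)}\Vert$. Therefore a smooth derivation has a smooth \textit{conjugate variable} $\xi\in N$, defined by
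$$\ttau(d(a))=\tau(\xi a)\quad\text{for all }a\in\CG.$$
The derivation $d^\dagger(a)=Jd(a^*)$ satisfies $d^\dagger(u_i)=-(u_i\ot u_i)JT_i$. It is smooth and has conjugate variable $\xi^*$. We call $d$ \textit{real} if $d=d^\dagger$.

\subsection{The flow of a real derivation}
Let $\tN=N*W^*(S)$, where $S$ is a standard semicircular element. We use the Fock model
$$L^2(\tN)=\bigoplus_{j\geqslant0}\h_j,\qquad\h_j=L^2(N)^{\ot(j+1)},$$
in which $N$ acts on the first leg and $S=\ell+\ell^*$ with $\ell z=1\ot z$. A tensor $X\in\NN_0\subset\h_1$ is the vector $X\#S$. In particular $S=1\ot1$. Let $\Pi_j$ be the projection onto $\h_j$ and $\Pi_{\geqslant2}=1-\Pi_0-\Pi_1$.

The tensors $g_0\ot\dots\ot g_j$ of group elements span the algebra $\Dom$ generated by $\Gamma$ and $S$. Such a tensor has \textit{length} $\sum|g_r|$. For $d=d_T$, define on $\Dom$
$$D_+(a_0\ot\dots\ot a_j)=\sum_{r=0}^ja_0\ot\dots\ot d(a_r)\ot\dots\ot a_j.$$
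By \eqref{eq_number} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq_Dplus}
\Vert D_+z\Vert_2\leqslant\Vert T\Vert\sqrt{(j+1)p}\,\Vert z\Vert_2\quad\text{if $z\in\h_j$ is supported in lengths}\leqslant p.
\end{equation}
For derivations with values in $\NN_0$, the next result is due to Voiculescu and Shlyakhtenko \cite{Vo,Sh09}; see \cite[Section 2]{Sh26b}.

\begin{prop}\label{prop_flow}
Let $d$ be a real smooth derivation with conjugate variable $\xi$. Then $D_+-D_+^*$ is essentially skew-adjoint on $\Dom$. Its closure $D$ satisfies
$$Da=d(a)\in\h_1\quad(a\in\CG),\qquad DS=-\xi,$$
and $e^{tD}$ restricts to an automorphism $\theta_t$ of $\tN$. If $d$ takes values in $\NN_0$, then $t\mapsto\theta_t(z)$ is norm differentiable for all $z\in\Dom$.
\end{prop}

\begin{proof}
Let $E_k$ be the projection onto the span of the tensors with $j+\sum|g_r|=k$, and put $\Lambda=\sum(1+k)E_k$. By \eqref{eq_Dplus},
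$$\Vert E_lD_+E_k\Vert\leqslant(1+k)\sum_{m\geqslant|k-l|-2}\Vert T^{(m)}\Vert.$$
So $D_+^*$ is defined on $\Dom$, and $\Vert E_lDE_k\Vert\leqslant(1+\min(k,l))c_{|k-l|}$ for a rapidly decreasing sequence $(c_r)$. The Schur test gives
$$\Vert Dz\Vert_2\leqslant C\Vert\Lambda z\Vert_2,\qquad|\langle Dz,\Lambda z\rangle+\langle\Lambda z,Dz\rangle|\leqslant C\Vert\Lambda^{1/2}z\Vert_2^2\qquad(z\in\Dom).$$
Essential skew-adjointness follows from Nelson's commutator theorem \cite[Theorem X.37]{RS}. The values of $Da$ and $DS$ are immediate from the definitions.

Suppose that $d$ takes values in $\NN_0$, so that $\xi\in\CG$. As operators on $\Dom$, we have $[D_+,a]=d(a)\#\ell$, $[D_+,\ell]=0$ and $[D_+,\ell^*]=-\Theta$, where $\Theta$ applies $(\tau\ot\id)\circ d$ to the first leg. Since $d$ is real,
$$\langle(\Theta+\Theta^*)a,b\rangle=\ttau\big(d(a)\cdot b^*+a\cdot d(b^*)\big)=\tau(\xi ab^*)\qquad(a,b\in\CG).$$
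Hence $[D,a]=d(a)\#S$ and $[D,S]=-\xi$. As $D1=0$, the map $D$ is a derivation of the algebra $\Dom$.

There are $C,r\geqslant1$ such that $D$ sends a monomial of length $p$ in $u_i^{\pm1},S/2$ to a combination of monomials of length at most $p+r$, whose coefficients have total mass at most $Cp$. So $\sum t^mD^mz/m!$ converges in operator norm for all $z\in\Dom$ and $|t|<1/(Cr)$. Its sum is $e^{tD}z$, and is multiplicative in $z$ by the Leibniz rule. Therefore the unitary $e^{tD}$, which fixes the vector $1$, normalizes $\tN$ for small $t$, and hence for all $t$. Norm differentiability follows as well.

In general, truncate $T$ in degree and take the real part of the resulting derivation. The corresponding operators converge to $D$ pointwise on the common core $\Dom$. Their unitary groups converge strongly to $e^{tD}$ \cite[Theorems VIII.21 and VIII.25]{RS}, so $e^{tD}$ normalizes $\tN$.
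\end{proof}

\subsection{Flows which almost fix the generators}
For each $k=2^L$ with $L\geqslant2$, choose a cyclic word of length $k$ in the two letters $u_1,u_2$ in which every word of length $L$ occurs exactly once \cite{dB}. Cut it open to obtain $w=w_1\cdots w_k\in\Gamma$, and put $p_j=w_1\cdots w_j$. We call these the \textit{de Bruijn words}. A word of length $1\leqslant r\leqslant L$ occurs at most $2^{-r}k$ times in $w$. The letter $u_2$ occurs $k/2$ times, in at least $k/4$ maximal runs.

We will use that $\Vert\sum g_j\ot V_j\Vert\leqslant\Vert\sum g_j\Vert$ for $g_j\in\Gamma$ and contractions $V_j$. This is seen by replacing a vector valued function on $\Gamma$ by its pointwise norm.

\begin{lemm}\label{lem_word}
The de Bruijn words satisfy $\Vert\partial_iw\Vert\leqslant C\sqrt k$.
\end{lemm}

\begin{proof}
It suffices to bound the norm of $\sum_{j=0}^kp_j$ on $\ell^2(\Gamma)$. Its matrix has an entry $1$ at $(y,g)$ whenever $y=p_jg$. Give this entry the type $r=i(y)-j$, where $i(y)$ is the length of the longest common prefix of $y$ and $w$. If $r>0$, then $g$ begins with $w_{j+1}\cdots w_{j+r}$. If $r<0$, then $g$ begins with $w_j^{-1}\cdots w_{j+r+1}^{-1}$.

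For a fixed type with $|r|<L$, there is at most one entry in each row, and at most $2^{-|r|}(k+1)$ in each column. For the types $|r|\geqslant L$ taken together, there is at most one entry in each column, and at most $k+1$ in each row. By the Schur test the norm is at most $\sqrt{k+1}\,(1+\sum_{r\in\Z}2^{-|r|/2})$.
\end{proof}

We consider smooth derivations $d$ such that
\begin{equation}\label{eq_large}
\Vert d(w)\Vert_2^2\geqslant ck\quad\text{for all the de Bruijn words.}
\end{equation}

\begin{lemm}\label{lem_small}
Let $d$ be a smooth derivation satisfying \eqref{eq_large}. There are smooth $Y_k\in\NN$ with $\Vert Y_k\Vert\to0$, and $c,C,t_0>0$, such that the flows $\theta^k$ of the real derivations
$$d_k(a)=d(a)Y_k+d^\dagger(a)JY_k$$
satisfy, for all $k$ and $0\leqslant t\leqslant t_0$,
$$\Vert\Pi_1\theta^k_t(S)\Vert_2\leqslant1-ct^2,\qquad\Vert\Pi_{\geqslant2}\theta_t^k(S)\Vert_2\leqslant Ct^3.$$
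If $d$ takes values in $\NN_0$, then $Y_k\in\NN_0$.
\end{lemm}

\begin{proof}
Let $\eta$ be the conjugate variable of $a\mapsto k^{-1}d(a)d(w)^*$. We have $\Vert\eta\Vert_2\geqslant\tau(\eta w)=k^{-1}\Vert d(w)\Vert_2^2\geqslant c$. Choose $\zeta\in\{1,\sqrt{-1}\}$ such that $\xi_k=\zeta\eta+\bar\zeta\eta^*$ satisfies $\Vert\xi_k\Vert_2\geqslant c$, and put $Y_k=\zeta k^{-1}d(w)^*$. Then $\xi_k$ is the conjugate variable of $d_k$, and $\Vert Y_k\Vert\leqslant Ck^{-1/2}$ by Lemma \ref{lem_word}.

Write $d=d_R$. We have $d_k=\sum_m(e_{k,m}+e_{k,m}^\dagger)$, where $e_{k,m}$ is the derivation given by
$$e_{k,m}(u_i)=\zeta k^{-1}\sum_{m'+m''=m}R_i^{(m')}\,d_{R^{(m'')}}(w)^*.$$
The values of $e_{k,m}+e_{k,m}^\dagger$ on the generators have degree at most $k+m+1$. By Lemma \ref{lem_word} they have norm at most $c_mk^{-1/2}$, where $(c_m)$ is rapidly decreasing and independent of $k$.

Let $D_k$ and $D_{k,m}$ be the operators associated with $d_k$ and $e_{k,m}+e_{k,m}^\dagger$. The operator $D_{k,m}$ changes lengths by at most $k+m+2$. By \eqref{eq_Dplus} and duality, its norm on the vectors of $\h_0\oplus\h_1\oplus\h_2$ supported in lengths $\leqslant p$ is at most $Cc_m\big((p+k+m+2)/k\big)^{1/2}$. Since $S$ has length $0$, we get for $r\leqslant3$
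$$\Vert D_{k,m_r}\cdots D_{k,m_1}S\Vert_2\leqslant Cc_{m_1}\cdots c_{m_r}(1+m_1+\dots+m_r)^{r/2}.$$
These bounds are summable and $D_k$ is closed. Hence $S$ is in the domain of $D_k^3$, and $\Vert D_k^rS\Vert_2\leqslant C$ for $r\leqslant3$, uniformly in $k$. The same series shows that $D_k\xi_k\in\h_1$. By Taylor's formula,
$$\Big\Vert\theta_t^k(S)-\Big(S-t\xi_k-\frac{t^2}2D_k\xi_k\Big)\Big\Vert_2\leqslant Ct^3.$$
Both estimates follow, because $\xi_k\in\h_0$ and $\langle D_k\xi_k,S\rangle=\Vert\xi_k\Vert_2^2\geqslant c^2$.
\end{proof}

\subsection{Absorption of the semicircular element}
Part (b) below is contained in \cite[Theorem 4.1]{Sh26b}. We include it since the same proof gives both parts.

\begin{prop}\label{prop_abs}
{\rm(a)} Let $h=h^*\in\CG$. If $d(h)=0$ for some smooth derivation satisfying \eqref{eq_large}, then there is an isomorphism $\alpha:N\to\tN$ with $\alpha(h)=h$.

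{\rm(b)} If $n=2$, there are an isomorphism $\alpha:N\to\tN$ and a unitary $U\in\tN$ with $\alpha(u_1)=u_1$ and $\alpha(u_2)=Uu_2U^*$.
\end{prop}

\begin{proof}
\textit{Step 1: a group with a length function.}
In case (a), let $\G$ be the group of automorphisms of $\tN$ that fix $h$, with $|\beta|=\max_i\Vert\beta(u_i)-u_i\Vert_2$. The derivations of Lemma \ref{lem_small} vanish on $h$. So $\theta_t^k\in\G$, and $|\theta^k_t|\leqslant t\max_i\Vert d_k(u_i)\Vert_2\to0$ as $k\to\infty$.

In case (b), let $\G$ consist of the pairs $(\beta,U)$, where $\beta$ is an automorphism and $U$ a unitary of $\tN$ with $\beta(u_1)=u_1$ and $\beta(u_2)=Uu_2U^*$. Put $(\beta,U)(\beta',U')=(\beta\beta',\beta(U')U)$ and $|(\beta,U)|=2\Vert U-1\Vert_2$. Take $d(u_1)=0$ and $d(u_2)=u_2\ot1-1\ot u_2$. The sum defining $d(w)$ telescopes along each run of $u_2$, so $\Vert d(w)\Vert_2^2\geqslant k/2$ and Lemma \ref{lem_small} applies. Here $d^\dagger=-d$. Thus $D_ku_1=0$ and $D_ku_2=[u_2,Z]$, where $Z=(Y_k-JY_k)\#S$ is skew-adjoint. The unitary solution of $U_t'=-\theta_t^k(Z)U_t$, $U_0=1$, makes $U_t^*\theta_t^k(u_2)U_t$ constant, and $\Vert U_t-1\Vert_2\leqslant t\Vert Z\Vert_2$. So $(\theta_t^k,U_t)$ is an element of $\G$ whose length tends to $0$. We drop the unitaries from the notation.

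In both cases $|\cdot|$ is symmetric and subadditive. If $|\beta|\to0$, then $\beta\to\id$ strongly on $\h_0$. For $g\in\Gamma$, the automorphism $\sigma_g$ which fixes $N$ and sends $S$ to $gSg^{-1}$ gives an element of $\G$ of length $0$.

\textit{Step 2: short elements bring $S$ close to $N$.}
For $z\in L^2(\tN)$ put
$$\rho(z)=\sup_{\varepsilon>0}\ \inf_{|\beta|<\varepsilon}\Vert(1-\Pi_0)\beta z\Vert_2,\qquad\kappa=\sup\{\rho(z):z\in\h_1,\ \Vert z\Vert_2=1\}\leqslant1.$$
The function $\rho$ is homogeneous, $1$-Lipschitz and invariant under translation by $\h_0$. Hence $\rho(z)\leqslant\kappa\Vert\Pi_1z\Vert_2+\Vert\Pi_{\geqslant2}z\Vert_2$. By subadditivity of the length, $\rho(z)\leqslant\liminf\rho(\beta_kz)$ whenever $|\beta_k|\to0$.

Fix $0<t\leqslant t_0$ and $X\in\NN_0$ with $\Vert X\Vert_2=1$. Put $X_g=X(g\ot g^{-1})$ for $g\in\Gamma$. The difference $\theta_t^k\sigma_g(X\#S)-X_g\#\theta^k_t(S)$ tends to $0$ in $L^2$ as $k\to\infty$. The projections $\Pi_j$ are $N$-bimodular, so
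\begin{equation}\label{eq_rho}
\rho(X\#S)\leqslant\liminf_k\Big(\kappa\Vert X_g\#\Pi_1\theta_t^k(S)\Vert_2+\Vert X_g\#\Pi_{\geqslant2}\theta_t^k(S)\Vert_2\Big).
\end{equation}
By Powers' averaging lemma \cite{Pow}, for finitely many $y\in\Gamma\setminus\{1\}$ there is a finite set $F\subset\Gamma$ making all the averages $|F|^{-1}\sum_{g\in F}g^{-1}yg$ arbitrarily small in norm. Apply this to the non trivial legs of the tensors occurring in $X^*X$, and use the inequality stated before Lemma \ref{lem_word}. Given $\varepsilon>0$, we obtain $F$ with
$$|F|^{-1}\sum_{g\in F}X_g^*X_g\leqslant(1+\varepsilon)^2.$$
The bimodule $\h_0^\perp$ is a multiple of the coarse one. Hence the average of $\Vert X_g\#y\Vert_2$ over $F$ is at most $(1+\varepsilon)\Vert y\Vert_2$ for every $y\in\h_0^\perp$. We average \eqref{eq_rho} over $F$, let $\varepsilon\to0$ and take the supremum over $X$. This gives
$$\kappa\leqslant\kappa(1-ct^2)+Ct^3.$$
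Letting $t\to0$ yields $\kappa=0$. In particular $\rho(S)=0$.

\textit{Step 3: passage to the limit} (compare \cite[Proposition 1.1]{Sh26b}).
Choose $\beta_m\in\G$ with $|\beta_m|\to0$ and $\Vert(1-\Pi_0)\beta_mS\Vert_2\to0$. The elements $y\in\tN$ with $\Vert\beta_my-E_N\beta_my\Vert_2\to0$ form a $\Vert\cdot\Vert_2$-closed $*$-subalgebra containing $\Gamma$ and $S$. So they exhaust $\tN$.

Let $(y_l)$ be $\Vert\cdot\Vert_2$-dense in $\tN$. Define $\alpha_0=\id$, $\alpha_j=\alpha_{j-1}\beta_{m_j}^{-1}$ and $x_{j,l}=E_N(\alpha_j^{-1}y_l)$, where $m_j$ is so large that the quantities
$$|\beta_{m_j}|,\qquad\Vert\alpha_jx_{j,l}-y_l\Vert_2\ \ (l\leqslant j),\qquad\Vert\beta_{m_j}x_{i,l}-x_{i,l}\Vert_2\ \ (l\leqslant i<j)$$
are all less than $2^{-j}$. We have $\Vert\alpha_jx-\alpha_{j-1}x\Vert_2=\Vert x-\beta_{m_j}x\Vert_2$. Thus $\alpha_j|_N$ converges pointwise in $\Vert\cdot\Vert_2$ to a trace preserving embedding $\alpha:N\to\tN$, with $\Vert\alpha x_{j,l}-y_l\Vert_2\leqslant2^{1-j}$ for $l\leqslant j$. Therefore $\alpha$ is onto. In case (a) it fixes $h$. In case (b) it fixes $u_1$, and the unitaries attached to the $\alpha_j$ converge in $\Vert\cdot\Vert_2$ to the required $U$.
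\end{proof}

\begin{cor}\label{cor_free}
Let $A\cong L(\Z)$ and let $K$ be a diffuse tracial von Neumann algebra. There is an isomorphism $A*K\to A*K*L(\Z)$ which is the identity on $A$.
\end{cor}

\begin{proof}
Take Haar unitaries $u_1$ generating $A$ and $u_2\in K$. With $n=2$, the two algebras are $N*_{W^*(u_2)}K$ and $\tN*_{W^*(u_2)}K$. The isomorphism $\mathrm{Ad}(U^*)\circ\alpha:N\to\tN$ fixes $u_2$, so it extends by the identity of $K$. Now compose with $\mathrm{Ad}(U)$.
\end{proof}

\section{The cup subalgebra}\label{sec_cup}

\subsection{A Fock space decomposition}
Let $\Pl=(\Pl_n)_{n\geqslant0}$ be a subfactor planar algebra of modulus $\delta>1$. We follow the conventions of \cite{JSW,Br}. An element of $\Pl_n$ is drawn with its $2n$ strings on top. For $x\in\Pl_n$ and $y\in\Pl_m$, let $x\circ_jy\in\Pl_{n+m-j}$ be obtained by joining the last $j$ strings of $x$ to the first $j$ strings of $y$. Put
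$$x\bullet y=x\circ_0y,\qquad xy=\sum_{j=0}^{\min(2n,2m)}x\circ_jy.$$
With the second product, $\bigoplus\Pl_n$ is a $*$-algebra. Its projection onto $\Pl_0=\C$ is a faithful trace $tr$, for which the $\Pl_n$ are mutually orthogonal. The GNS construction gives a II$_1$ factor $M$. The cup subalgebra $A$ is generated by the one-string diagram $\cup\in\Pl_1$.

For $n\geqslant1$ define
$$\Ir_n=\Pl_n\ominus\mathrm{span}\bigcup_{0<a<n}\Pl_a\bullet\Pl_{n-a},\qquad\Ir=\bigoplus_{n\geqslant1}\Ir_n.$$
The space $\Ir$ is self-adjoint and $\Ir_1=\Pl_1$. By isotopy, the following are equivalent for $x\in\Pl_{a+b}$:
\begin{equation}\label{eq_irr}
x\perp\Pl_a\bullet\Pl_b,\qquad\Pl_a\circ_{2a}x=0,\qquad x\circ_{2b}\Pl_b=0.
\end{equation}
For $x\in\Ir_n$ and $y\in\Ir_m$ put
$$x\star y=\sum_{0<j<\min(2n,2m)}x\circ_jy.$$
Each term lies in $\Ir$. Indeed, if $a+b=n+m-j$ with $a,b>0$, then $2a\leqslant2n-j$ or $2b\leqslant2m-j$, and \eqref{eq_irr} applies to $x$ or to $y$ respectively.

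\begin{lemm}\label{lem_fock}
The space $(\Ir,\star)$ is a $*$-algebra with unit $\cup$ and faithful positive trace $\Tr(x)=\langle x,\cup\rangle$. Its GNS representation generates a finite von Neumann algebra $Q$. The elements $Y(x)=x+\Tr(x)1$, $x\in\Ir$, generate $M$ and have free cumulants
$$\kappa_r(Y(x_1),\dots,Y(x_r))=\Tr(x_1\star\dots\star x_r).$$
\end{lemm}

\begin{proof}
By induction on the degree, $1$ and the products $y_1\bullet\dots\bullet y_r$ of homogeneous elements of $\Ir$ span $\bigoplus\Pl_n$. Two such products are orthogonal if their first factors have different degrees, by \eqref{eq_irr}. If these degrees agree, the inner product of the first factors splits off, because $\Pl_0=\C$. Thus $L^2(M)$ is the full Fock space over the closure $\overline\Ir$, with $\bullet$ as tensor product.

Let $x\in\Ir_n$, $y\in\Ir_m$ and let $z$ be homogeneous. By \eqref{eq_irr}, the term $x\circ_j(y\bullet z)$ vanishes for $j\geqslant\min(2n,2m)$, unless $n=m$. Hence
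\begin{equation}\label{eq_fock}
x(y\bullet z)=x\bullet y\bullet z+(x\star y)\bullet z+tr(xy)z.
\end{equation}
It follows by induction that $\Ir$ generates $M$. Moreover, $y\mapsto x\star y$ is the compression to $\overline\Ir$ of left multiplication by $x$. So it is bounded, with adjoint $y\mapsto x^*\star y$.

For $x,y,z\in\Ir$, the component of $x(yz)$ in $\Ir$ is $x\star(y\star z)+tr(xy)z+tr(yz)x$. The mirror image of \eqref{eq_fock} gives the same expression for $(xy)z$, with first term $(x\star y)\star z$. Thus $\star$ is associative. By isotopy $\cup$ is its unit, and so $\Tr(x\star y)=tr(xy)$. This proves the first two assertions.

Finally, \eqref{eq_fock} writes $x$ as the sum of the creation operator of $x$, the gauge operator of $x\star\cdot$ and the annihilation operator of $x^*$. By \cite[Proposition 13.5]{NS}, the only non zero cumulants of such operators have an annihilation operator first, a creation operator last and gauge operators in between. For $r\geqslant2$ they give $\langle x_2\star\dots\star x_r,x_1^*\rangle=\Tr(x_1\star\dots\star x_r)$. The case $r=1$ is clear.
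\end{proof}

\subsection{Construction of a free complement}
Lemma \ref{lem_fock} identifies $M$ with a free Poisson algebra. Such algebras, and free product decompositions of them, are studied by Yang \cite{Ya}. We need to keep track of $\cup$, and do so by passing to a corner of a free product, in the manner of Dykema \cite{Dy}.

\begin{prop}\label{prop_cup}
The element $h=\cup+\delta1$ is positive and invertible. The algebra $K$ generated by $\{h^{-1/2}Y(x)h^{-1/2}:x\in\Ir\}$ is diffuse, and $M=A*K$.
\end{prop}

\begin{proof}
Since $\Tr(\cup)=\delta$, the element $h=Y(\cup)$ is free Poisson of rate $\delta>1$. So it is positive and invertible, and $A\cong L(\Z)$. Consider the tracial free product
$$(\mathcal M,\varphi)=(A\oplus\C)*(Q,\delta^{-1}\Tr),$$
where $\varphi|_A=\delta^{-1}tr$. Let $e$ be the unit of $A$. The Kreweras complement $\pi\mapsto\pi^c$ is a bijection of the non-crossing partitions $NC(r)$ with $|\pi|+|\pi^c|=r+1$. Thus $\varphi(h^r)=\sum_\pi\delta^{|\pi|-1}=\sum_\pi\delta^{r-|\pi|}$, which says that $h$ has cumulants $\delta^{r-1}$ in $\mathcal M$. The formula for moments of products of free variables \cite[Theorem 14.4]{NS} gives
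$$\delta\varphi(hx_1\cdots hx_r)=\sum_{\pi\in NC(r)}\delta^{r+1-|\pi|}\varphi_{\pi^c}[x_1,\dots,x_r]=\sum_{\pi\in NC(r)}\Tr_\pi[x_1,\dots,x_r]$$
for $x_i\in\Ir\subset Q$, where a subscript partition means the product over its blocks. By Lemma \ref{lem_fock}, this is $tr(Y(x_1)\cdots Y(x_r))$. Hence $Y(x)\mapsto h^{1/2}xh^{1/2}$ extends to an embedding of $M$ into $(e\mathcal Me,\delta\varphi)$. It is the identity on $A$ and sends $K$ onto $W^*(eQe)$.

The algebras $A\oplus\C$ and $W^*(e,Q)$ are free with amalgamation over $\C e\oplus\C(1-e)$. The trace zero elements of $A$ and of $eW^*(e,Q)e$ have zero expectation onto that subalgebra. So $A$ and $K$ are free. They generate all the $Y(x)$, and thus $M=A*K$.

It remains to find a self-adjoint $x\in Q$ such that the law of $exe$ in $e\mathcal Me$ has no atom. If $\dim\Pl_1>1$, take a non trivial projection $x\in\Pl_1\subset Q$. A non zero projection of $\Pl_1$ has $\Tr$ at least $1$, since its square is a local index. Therefore $\varphi(e)\leqslant\varphi(x)\leqslant1-\varphi(e)$, and for free projections this excludes atoms of $exe$.

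If $\dim\Pl_1=1$, let $\Cup\in\Pl_2$ be the diagram of two nested cups. Put
$$x_0=\cup,\qquad x_1=\Cup-\delta^{-1}\cup\bullet\cup\in\Ir_2,\qquad x_{m+1}=x_1\circ_1x_m\in\Ir_{m+2}.$$
Let $m\geqslant1$ and $\lambda=\delta-\delta^{-1}$. A cap on the first two strings kills $x_m$. So $x_1\circ_2x_m=x_m$, and $x_1\circ_3x_m$ is $x_m$ with its second and third strings capped. That cap turns $x_1$ into $\lambda\cup$, and hence $x_m$ into $\lambda x_{m-1}$. We get
$$x_1\star x_0=x_1,\qquad x_1\star x_m=x_{m+1}+x_m+\lambda x_{m-1}.$$
The $x_m$ are orthogonal, and this is the recursion of the centered free Poisson law of rate $\lambda$. So $x=x_1+\lambda\cup$ is free Poisson of rate $\lambda$ in $Q$. The cumulants of $\delta exe$ in $e\mathcal Me$ are $\delta$ times those of $x$ \cite[Theorem 14.10]{NS}. Thus $\delta exe$ is free Poisson of rate $\delta^2-1$. This rate is at least $1$ by Jones' index theorem \cite{Jo}, so there is no atom.
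\end{proof}

\section{The radial MASA}\label{sec_rad}

We return to the notation of Section \ref{sec_abs}. Put $q=2n-1$, $\chi=\sum_i(u_i+u_i^{-1})$ and $B=W^*(\chi)$.

\subsection{Basic facts on the radial element}
By Kesten \cite{Ke}, the spectrum of $\chi$ is $I=[-2\sqrt q,2\sqrt q]$ and its law is
$$d\mu(t)=\frac{(q+1)\sqrt{4q-t^2}}{2\pi((q+1)^2-t^2)}\,dt.$$
Let $\nu$ be the semicircular probability measure on $I$. The density $d\mu/d\nu$ is positive and analytic near $I$. The orthonormal polynomials of $\nu$ are given by $P_{-1}=0$, $P_0=1$ and $tP_m=\sqrt q(P_{m+1}+P_{m-1})$.

The polynomials in $\chi$ are the finitely supported functions that are constant on spheres. So $\V=\{a\in\CG:E_B(a)=0\}$ consists of the elements whose coefficients sum to zero on each sphere. Let $W\subset\V$ be the span of the elements
\begin{equation}\label{eq_W}
\sum_lc_l\,gl,\qquad\sum_lc_l=0,
\end{equation}
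where $g\in\Gamma$ and $l$ runs over the letters $u_i^{\pm1}$ for which $gl$ is reduced.

Let $b\in W$ have degree $r$. By induction on $m$, the element $bP_m(\chi)$ has degree $r+m$, and its coefficient at a word is $q^{-m/2}$ times the coefficient of $b$ at the prefix of length $r$. Decompose a function on a sphere into martingale differences by conditioning on longer and longer prefixes. This shows that $b\ot p\mapsto b\,p(\chi)$ is an isometric bijection
\begin{equation}\label{eq_module}
W\ot\C[t]\longrightarrow\V,\qquad\text{where }\C[t]\subset L^2(I,\nu).
\end{equation}

The elements $\gamma_i=u_i\ot u_i$ are free Haar unitaries, and $\partial_i\chi=1-\gamma_i^*$. Put
$$\Delta=\sum_i(1-\gamma_i^*)(1-\gamma_i)=2n-\sum_i(\gamma_i+\gamma_i^*).$$
Since $2\sqrt q<2n$, the Neumann series shows that $\Delta$ has a smooth inverse. So $T_i^0=(1-\gamma_i)\Delta^{-1}$ defines a smooth derivation $d_0$ with
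$$d_0(\chi)=1\ot1.$$

\begin{lemm}\label{lem_radabs}
There is an isomorphism $N\to\tN$ which is the identity on $B$.
\end{lemm}

\begin{proof}
The smooth derivation $d(a)=\partial_1a-d_0(a)\partial_1\chi$ vanishes on $\chi$. We have $d(u_2)=-(1-\gamma_2)\Delta^{-1}(1-\gamma_1^*)$, which is non zero as a product of injective operators. Let $\epsilon:\Gamma\to\Z$ be the exponent sum, and grade $\NN$ by the homomorphism $g\ot g'\mapsto\epsilon(g)-\epsilon(g')$. All $\gamma_i$, and hence all $d(u_i)$, have grade $0$. For a de Bruijn word $w$, the $j$th term of
$$d(w)=\sum_{j=1}^k(p_{j-1}\ot p_j^{-1}w)\,d(w_j)$$
has grade $2j-1-k$. These terms are therefore orthogonal, and $\Vert d(w)\Vert_2^2\geqslant\frac k2\Vert d(u_2)\Vert_2^2$. Proposition \ref{prop_abs}(a) applies.
\end{proof}

\subsection{A relative Poincar\'e inequality}
Define $\LL:\V\oplus\NN_0\to\NN_0^n$ by
$$\LL(a,G)=(\partial_ia-G\,\partial_i\chi)_{1\leqslant i\leqslant n}.$$
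For every tuple $T$ we have
\begin{equation}\label{eq_L}
\sum_i\LL(a,G)_i\,T_i=d_T(a)-G\,d_T(\chi).
\end{equation}
The proof of the next lemma starts from a variant of the identity behind Voiculescu's free Poincar\'e inequality; see \cite{Da}.

\begin{lemm}\label{lem_poincare}
We have $\Vert a\Vert_2\leqslant C\Vert\LL(a,G)\Vert_2$ for all $a\in\V$ and $G\in\NN_0$.
\end{lemm}

\begin{proof}
The smooth derivation
$$d_1(a)=a\ot1-1\ot a-d_0(a)(\chi\ot1-1\ot\chi)$$
vanishes on $\chi$. By \eqref{eq_L}, it suffices to prove that $\Vert a\Vert_2\leqslant C\Vert d_1(a)\Vert_2$ on $\V$.

For $t\in I$ and $y\in\CG$, let $\phi_t(y)$ be the value at $t$ of the polynomial $E_B(y)$. We have $\phi_t(\chi y)=\phi_t(y\chi)=t\phi_t(y)$ and $|\phi_t(y)|\leqslant\Vert y\Vert$. By rapid decay, $\phi_t$ has $L^2$-norm at most $C(1+m)^C$ on degrees $\leqslant m$, uniformly in $t$. Hence $(\id\ot\phi_t)X\in L^2(N)$ is defined for smooth $X$, and
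\begin{equation}\label{eq_disint}
\Vert X\Vert_2^2\geqslant\Vert(\id\ot E_B)X\Vert_2^2=\int_I\Vert(\id\ot\phi_t)X\Vert_2^2\,d\mu(t).
\end{equation}

Put $\Phi_t=(\id\ot\phi_t)\circ d_0$. We claim that
\begin{equation}\label{eq_Phi}
\Vert\Phi_t(b)\Vert_2\leqslant C\Vert b\Vert_2\quad\text{for all }b\in W,\ t\in I.
\end{equation}
Let $(\partial_ib)_r$ be the part of $\partial_ib$ whose second leg has length $r$. Each word contributes at most two tensors to it, so $\Vert(\partial_ib)_r\Vert_2\leqslant\sqrt2\Vert b\Vert_2$. Suppose that $b$ is of the form \eqref{eq_W} and $r\geqslant2$. The second legs of $(\partial_ib)_r$ are then equal to $\sum c_l\,\beta l$, where $\beta$ is the suffix of $g$ of length $r-1$. If $|y|\leqslant r-2$, then $y\beta$ ends with the same letter as $g$. So $\sum c_l\,y\beta l$ lies in $W$ and is killed by $\phi_t$. By linearity, for all $b\in W$,
$$\Phi_t(b)=\sum_i\sum_{m\geqslant0}\ \sum_{r\leqslant m+1}(\id\ot\phi_t)\big((\partial_ib)_r\,(T_i^0)^{(m)}\big).$$
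The second legs in the $m$th term have length at most $2m+1$. Thus the sum has norm at most $C\sum_m(1+m)^C\Vert(T^0)^{(m)}\Vert\,\Vert b\Vert_2$. This proves \eqref{eq_Phi}.

For $b\in W$ we have $\phi_t(b)=0$, and so
$$(\id\ot\phi_t)d_1(b)=b-\Phi_t(b)(\chi-t).$$
Multiply on the right by the spectral projection $e$ of $\chi$ for $[t-\eta,t+\eta]$, where $0<\eta\leqslant1$. By \eqref{eq_module}, $\Vert be\Vert_2^2=\nu([t-\eta,t+\eta])\Vert b\Vert_2^2\geqslant c\eta^{3/2}\Vert b\Vert_2^2$. With \eqref{eq_Phi} we obtain
$$\Vert(\id\ot\phi_t)d_1(b)\Vert_2\geqslant(c\eta^{3/4}-C\eta)\Vert b\Vert_2.$$
Fix $\eta$, independent of $t$, so small that this constant is positive.

Now write $a\in\V$ as $\sum b_mP_m(\chi)$ with $b_m\in W$, and put $a(t)=\sum P_m(t)b_m\in W$. Since $d_1(\chi)=0$, we have $(\id\ot\phi_t)d_1(a)=(\id\ot\phi_t)d_1(a(t))$. By \eqref{eq_disint} and \eqref{eq_module},
$$\Vert d_1(a)\Vert_2^2\geqslant c\int_I\Vert a(t)\Vert_2^2\,d\nu(t)=c\Vert a\Vert_2^2.\qedhere$$
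\end{proof}

\subsection{A derivation with radial conjugate variable}
Lemma \ref{lem_poincare} lets us correct $d_0$ by duality. To see that the correction is smooth, we conjugate by weights, as in Agmon's method for elliptic equations \cite{Ag}.

\begin{lemm}\label{lem_correct}
There is a smooth derivation $d_2$ with $d_2(\chi)=1\ot1$ and $\ttau(d_2(a))=0$ for all $a\in\V$.
\end{lemm}

\begin{proof}
Let $\xi_0$ be the conjugate variable of $d_0$, and put $\psi(a,G)=\tau(\xi_0a)$. Let $\mathcal K_m\subset\V\oplus\NN_0$ be the finite dimensional space of pairs supported in degrees $\leqslant m$. By Lemma \ref{lem_poincare}, $\psi$ vanishes on $\ker\LL$. So there is $x_m\in\mathcal K_m$ with
\begin{equation}\label{eq_galerkin}
\langle\LL x,\LL x_m\rangle=\psi(x)\quad\text{for all }x\in\mathcal K_m.
\end{equation}
Let $\Lambda$ multiply the part of degree $j$ by $1+j$, on each of the spaces involved. It preserves $\mathcal K_m$. We claim that $\sup_m\Vert\Lambda^p\LL x_m\Vert_2<\infty$ for every integer $p\geqslant0$.

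Right multiplication by $(T_i^0)^{(j)}$ shifts degrees by at most $j$, and has rapidly decreasing norm. Hence right multiplication by $T_i^0$ is bounded for the norm $\Vert\Lambda^{-1/2}\cdot\Vert_2$. By \eqref{eq_number} we get $\Vert\Lambda^{-1/2}d_0(a)\Vert_2\leqslant C\Vert a\Vert_2$. By \eqref{eq_L} we have $G=d_0(a)-\sum_i\LL(a,G)_iT_i^0$. So Lemma \ref{lem_poincare} improves to
\begin{equation}\label{eq_coercive}
\Vert a\Vert_2+\Vert\Lambda^{-1/2}G\Vert_2\leqslant C\Vert\LL(a,G)\Vert_2.
\end{equation}

Put $\omega=(r+\Lambda)^p$ with $r\geqslant4$, and $E_\pm=\omega^{\mp1}\LL\omega^{\pm1}-\LL$. Split $\LL$ into pieces which shift the degree by a fixed integer between $-2$ and $2$. On inputs of degree $j$, conjugation by $\omega^{\pm1}$ multiplies each piece by a scalar $1+O_p((r+1+j)^{-1})$. Using \eqref{eq_number}, the inequality $r+\Lambda\geqslant(r\Lambda)^{1/2}$ and \eqref{eq_coercive}, we get
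$$\Vert E_\pm(a,G)\Vert_2\leqslant C_p\big(\Vert(r+\Lambda)^{-1}\Lambda^{1/2}a\Vert_2+\Vert(r+\Lambda)^{-1}G\Vert_2\big)\leqslant C_pr^{-1/2}\Vert\LL(a,G)\Vert_2.$$
Fix $r$ such that the last constant is at most $1/4$. Let $y=\omega x_m$, and take $x=\omega y$ in \eqref{eq_galerkin}. Then
$$\tfrac7{16}\Vert\LL y\Vert_2^2\leqslant|\langle\LL y+E_+y,\LL y+E_-y\rangle|=|\psi(\omega y)|\leqslant C\Vert\omega\xi_0\Vert_2\Vert\LL y\Vert_2.$$
Since $\xi_0$ is smooth, $\LL y$ is bounded independently of $m$. So is $\omega\LL x_m=\LL y+E_-y$, which proves the claim.

Let $(Y_i)$ be a weak limit point of $(\LL x_m)_m$ in $L^2(\NN)^n$. It is smooth by the claim. With $T_i=Y_i^*$, equations \eqref{eq_galerkin} and \eqref{eq_L} give
$$\ttau\big(d_T(a)-G\,d_T(\chi)\big)=\ttau(d_0(a))\quad\text{for all }a\in\V,\ G\in\NN_0.$$
Taking $a=0$ shows that $d_T(\chi)=0$. Thus $d_2=d_0-d_T$ has the required properties.
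\end{proof}

The rotation in the next proof is an exact form of the approximate one used in \cite[Section 2]{Sh26b}.

\begin{prop}\label{prop_rot}
There is an automorphism $\theta$ of $\tN$ with $\theta(W^*(S))=B$. In particular, $\tN=B*\theta(N)$.
\end{prop}

\begin{proof}
Let $f:I\to[-2,2]$ be the increasing bijection that carries $\mu$ to the standard semicircular law $\sigma$, and put $s=f(\chi)$. For both laws, the mass within distance $x$ of an endpoint is $x^{3/2}$ times a positive analytic function of $x$. Its power $2/3$ is thus an analytic local coordinate. It follows that $f$ is analytic near $I$ and that $f'>0$ on $I$. So
$$F(t,t')=\frac{t-t'}{f(t)-f(t')}$$
is real, symmetric and analytic near $I^2$. It is uniformly approximated by polynomials of degree $m$ with a rapidly decreasing error. Therefore $F=F(\chi\ot1,1\ot\chi)$ is smooth, and $JF=F$.

Consider the smooth derivation $d(a)=d_2(a)F$, for which $d(\chi)=F$. We show that its conjugate variable is $s$. Let $a\in\V$ and $b,b'\in\C[\chi]$. Then $bab'\in\V$, while $d_2(b)$ and $d_2(b')$ lie in $B\ot B$. The Leibniz rule and traciality give
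$$\ttau\big(d_2(a)(b\ot b')\big)=\ttau\big(b\cdot d_2(a)\cdot b'\big)=\ttau(d_2(bab'))=0.$$
Hence $\ttau(d(a))=0=\tau(sa)$. Now let $p$ be a polynomial and $g=p\circ f^{-1}$. Integration by parts for the semicircular law gives
$$\ttau(d(p(\chi)))=\iint\frac{g(x)-g(x')}{x-x'}\,d\sigma(x)d\sigma(x')=\int xg(x)\,d\sigma(x)=\tau(s\,p(\chi)).$$
Since $\CG=\V\oplus\C[\chi]$, the conjugate variable is $s$.

Replacing $d$ by $(d+d^\dagger)/2$ changes neither $d(\chi)$ nor the conjugate variable. So we may assume that $d$ is real, and apply Proposition \ref{prop_flow}. We have $DS=-s$. Take polynomials $p_m\to f$ in $C^1(I)$. The vector $Dp_m(\chi)$ is the function
$$\frac{p_m(t)-p_m(t')}{f(t)-f(t')}$$
of $(\chi\ot1,1\ot\chi)$, which converges uniformly to $1\ot1=S$. As $D$ is closed, $Ds=S$. Therefore $\theta_t(S)=(\cos t)S-(\sin t)s$, and $\theta=\theta_{\pi/2}$ maps $W^*(S)$ onto $W^*(s)=B$.
\end{proof}

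\subsection{Proof of Theorem \ref{main}}
By Corollary \ref{cor_free}, the generator inclusions $L(\Z)\subset L(\Z)*L(\F_m)$, $1\leqslant m<\infty$, are all isomorphic. It is therefore enough to identify each inclusion in the theorem with one of them.

For the radial MASA, Lemma \ref{lem_radabs} and Proposition \ref{prop_rot} give
$$(B\subset N)\cong(B\subset\tN)\cong(L(\Z)\subset L(\Z)*L(\F_n)).$$
In particular $B\subset L(\F_n)$ is isomorphic to $W^*(u_1)\subset L(\F_n)$. This is the last assertion of the theorem.

For the cup subalgebra, Proposition \ref{prop_cup} gives $M=A*K$ with $A\cong L(\Z)$ and $K$ diffuse. Since $K*L(\Z)\cong M$, Corollary \ref{cor_free} yields
$$(A\subset M)\cong(A\subset A*K*L(\Z))\cong(L(\Z)\subset L(\Z)*M).$$
The factor $M$ is an interpolated free group factor $L(\F_t)$ with $1<t\leqslant\infty$, by \cite{GJS11} in finite depth and \cite{Har} in infinite depth. All of these are isomorphic to $L(\F_2)$ by \cite{OAI}. (This also follows from the isomorphism $L(\F_2)\cong L(\F_3)$ given by Corollary \ref{cor_free}, together with R\u adulescu's theorem \cite{Ra} that they are all isomorphic as soon as two with distinct finite parameters are.) Hence $A\subset M$ is isomorphic to $L(\Z)\subset L(\Z)*L(\F_2)$.\qed

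\begin{thebibliography}{CFRW10}

\bibitem[Agm82]{Ag} S.~Agmon, \textit{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton Univ. Press, 1982.

\bibitem[BC22]{BeC} S.~Belinschi and M.~Capitaine, Strong convergence of tensor products of independent G.U.E. matrices, preprint, 2022.

\bibitem[BC23]{BoC} C.~Bordenave and B.~Collins, Norm of matrix-valued polynomials in random unitaries and permutations, preprint, 2023.

\bibitem[BDH24]{BDH} N.~Boschert, E.~Davis and P.~Hiatt, A class of freely complemented von Neumann subalgebras of $L\F_n$, arXiv:2411.05136.

\bibitem[BP23]{BP} R.~Boutonnet and S.~Popa, Maximal amenable MASAs of radial type in the free group factors, arXiv:2302.13355.

\bibitem[Bro14]{Br} A.~Brothier, The cup subalgebra of a II$_1$ factor given by a subfactor planar algebra is maximal amenable, \textit{Pacific J. Math.} 269 (2014), 19--29.

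\bibitem[BW15]{BW} A.~Brothier and C.~Wen, The cup subalgebra has the absorbing amenability property, arXiv:1510.06075.

\bibitem[CFRW10]{CFRW} J.~Cameron, J.~Fang, M.~Ravichandran and S.~White, The radial masa in a free group factor is maximal injective, \textit{J. London Math. Soc.} 82 (2010), 787--809.

\bibitem[Dab10]{Da} Y.~Dabrowski, A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption, \textit{J. Funct. Anal.} 258 (2010), 3662--3674.

\bibitem[dB46]{dB} N.~G.~de Bruijn, A combinatorial problem, \textit{Nederl. Akad. Wetensch. Proc.} 49 (1946), 758--764.

\bibitem[Dyk93]{Dy} K.~Dykema, Free products of hyperfinite von Neumann algebras and free dimension, \textit{Duke Math. J.} 69 (1993), 97--119.

\bibitem[GJS10]{GJS10} A.~Guionnet, V.~F.~R.~Jones and D.~Shlyakhtenko, Random matrices, free probability, planar algebras and subfactors, \textit{Clay Math. Proc.} 11 (2010), 201--239.

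\bibitem[GJS11]{GJS11} A.~Guionnet, V.~F.~R.~Jones and D.~Shlyakhtenko, A semi-finite algebra associated to a subfactor planar algebra, \textit{J. Funct. Anal.} 261 (2011), 1345--1360.

\bibitem[Haa79]{Haa} U.~Haagerup, An example of a non nuclear $C^*$-algebra which has the metric approximation property, \textit{Invent. Math.} 50 (1979), 279--293.

\bibitem[Har13]{Har} M.~Hartglass, Free product von Neumann algebras associated to graphs, and Guionnet, Jones, Shlyakhtenko subfactors in infinite depth, \textit{J. Funct. Anal.} 265 (2013), 3305--3324.

\bibitem[Hay22]{Hay} B.~Hayes, A random matrix approach to the Peterson--Thom conjecture, \textit{Indiana Univ. Math. J.} 71 (2022), 1243--1297.

\bibitem[Hou15]{Ho} C.~Houdayer, Gamma stability in free product von Neumann algebras, \textit{Comm. Math. Phys.} 336 (2015), 831--851.

\bibitem[Jol90]{Jol} P.~Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups, \textit{Trans. Amer. Math. Soc.} 317 (1990), 167--196.

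\bibitem[Jon83]{Jo} V.~F.~R.~Jones, Index for subfactors, \textit{Invent. Math.} 72 (1983), 1--25.

\bibitem[JSW10]{JSW} V.~F.~R.~Jones, D.~Shlyakhtenko and K.~Walker, An orthogonal approach to the subfactor of a planar algebra, \textit{Pacific J. Math.} 246 (2010), 187--197.

\bibitem[Kes59]{Ke} H.~Kesten, Symmetric random walks on groups, \textit{Trans. Amer. Math. Soc.} 92 (1959), 336--354.

\bibitem[NS06]{NS} A.~Nica and R.~Speicher, \textit{Lectures on the combinatorics of free probability}, Cambridge Univ. Press, 2006.

\bibitem[Ope26]{OAI} OpenAI, An isomorphism of the free group factors, preprint, September 2026, github.com/openai/math.

\bibitem[Pop83]{Po83} S.~Popa, Maximal injective subalgebras in factors associated with free groups, \textit{Adv. Math.} 50 (1983), 27--48.

\bibitem[Pow75]{Pow} R.~T.~Powers, Simplicity of the $C^*$-algebra associated with the free group on two generators, \textit{Duke Math. J.} 42 (1975), 151--156.

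\bibitem[Rad94]{Ra} F.~R\u adulescu, Random matrices, amalgamated free products and subfactors of the von Neumann algebra of a free group, of noninteger index, \textit{Invent. Math.} 115 (1994), 347--389.

\bibitem[RS]{RS} M.~Reed and B.~Simon, \textit{Methods of modern mathematical physics}, vols. I and II, Academic Press, 1972 and 1975.

\bibitem[Shl09]{Sh09} D.~Shlyakhtenko, Lower estimates on microstates free entropy dimension, \textit{Anal. PDE} 2 (2009), 119--146.

\bibitem[Shl26a]{Sh26a} D.~Shlyakhtenko, On the II$_1$ factors of Fuchsian groups, arXiv:2609.11074.

\bibitem[Shl26b]{Sh26b} D.~Shlyakhtenko, On the isomorphism of semicircular algebras, arXiv:2610.19590.

\bibitem[Voi02]{Vo} D.~Voiculescu, Cyclomorphy, \textit{Int. Math. Res. Not.} 2002, no.~6, 299--332.

\bibitem[Wen15]{We} C.~Wen, Maximal amenability and disjointness for the radial masa, arXiv:1505.00302.

\bibitem[Yan25]{Ya} Z.~Yang, On von Neumann algebras generated by free Poisson random weights, arXiv:2504.03087.

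\end{thebibliography}

\end{document}
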